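# Simplicity of the Lyapunov Spectrum for the Stochastic 2D Navier–Stokes Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Lyapunov exponents of the two dimensional Navier–Stokes equation on the torus, driven by an additive noise that is white in time and smooth in space. Under the usual Hörmander condition, which four forced modes can satisfy, we prove that every finite exponent is simple. If all modes are forced, with amplitudes decaying no faster than exponentially, we also prove that no exponent equals $-\infty$. The spectrum is then an infinite, strictly decreasing sequence. Both results hold at every viscosity. Simplicity rests on the nondegeneracy of the Malliavin matrix of the solution taken together with a finite frame of tangent vectors.

## 1. Introduction

Let $w$ be the vorticity of an incompressible fluid with zero mean velocity on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. It obeys
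$$
\partial_t w+B(w,w)=\nu\Delta w+f+\partial_tW. \tag{1.1}
$$
Here $\nu>0$, the force $f$ is smooth, time independent and of mean zero, and $B(w,\tilde w)=\mathcal Kw\cdot\nabla\tilde w$ with $\mathcal K=\nabla^\perp\Delta^{-1}$.

Let $H$ be the space of real $L^2$ functions of mean zero, with norm $\|\cdot\|$. Its inner product $\langle\cdot,\cdot\rangle$ is extended bilinearly to complex functions. We write $\|\cdot\|_s$ for the norm of the mean zero Sobolev space $H^s$, and $\mathcal S=\bigcap_sH^s$. Split $\mathbb Z^2_0=\mathbb Z^2\setminus\{0\}$ into opposite half lattices $\mathbb Z^2_\pm$. Put $\phi_k=\sin(k\cdot x)$ on $\mathbb Z^2_+$ and $\phi_k=\cos(k\cdot x)$ on $\mathbb Z^2_-$. The noise is
$$
W(t)=\sum_{k\in\mathbb Z^2_0}q_kW_k(t)\phi_k,\qquad q_k\ge0,\qquad \sum_kq_k^2|k|^{2s}<\infty\ \text{ for all }s, \tag{1.2}
$$
with independent standard Brownian motions $W_k$. The set of forced modes is $\mathcal Z=\{k:q_k>0\}$.

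Set $L_\psi\rho=B(\psi,\rho)+B(\rho,\psi)$, and let $J_{s,t}$ be the solution operator of the linearized equation
$$
\partial_t\rho=\nu\Delta\rho-L_w\rho. \tag{1.3}
$$
Fix any ergodic invariant probability measure $\mu$ of the Markov chain $w(0),w(1),\dots$, and let $w(0)$ have law $\mu$. By Ruelle's multiplicative ergodic theorem [22], the singular values $s_i$ of the Jacobian have almost sure deterministic growth rates
$$
\lambda_i=\lim_{n\to\infty}\tfrac1n\log s_i(J_{0,n})\in[-\infty,\infty),\qquad \lambda_1\ge\lambda_2\ge\cdots\to-\infty .
$$
The following statement is a special case of Theorems 3.2 and 3.3.

**Theorem 1.1.** *Let $\nu$, $f$ and $\mu$ be as above.*

1. *For the noise $W=W_1\sin x_1+W_2\cos x_1+W_3\sin(x_1+x_2)+W_4\cos(x_1+x_2)$, every finite exponent is simple: $\lambda_i>-\infty$ implies $\lambda_i>\lambda_{i+1}$.*
2. *For the noise with $q_k=e^{-|k|}$, all the exponents are finite and $\lambda_1>\lambda_2>\lambda_3>\cdots$.*

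For products of independent random matrices, simplicity goes back to Guivarc'h and Raugi [7] and Goldsheid and Margulis [6]. Two difficulties appear for a parabolic equation. First, the Jacobians are compact, so the exponents may be $-\infty$; this does occur for some advection–diffusion equations [21]. Second, successive Jacobians are correlated through an infinite dimensional state.

The ergodic theory of (1.1) with degenerate noise was developed by Hairer and Mattingly [8, 9]. Less is known about the exponents. Bedrossian and Punshon-Smith [4] proved $\lambda_1>0$ for Galerkin truncations at small viscosity. For the full equation, with all modes forced and power law amplitudes, Hairer, Punshon-Smith, Rosati and Yoo [11] proved $\lambda_1>-\infty$, building on [12]. For such noise, Lian, Liu and Lu [16] and Punshon-Smith and Rosati [20] recently proved that the projective process has a unique stationary measure, and deduced a Furstenberg–Khasminskii formula for $\lambda_1$. These theorems concern the first exponent and do not address its multiplicity. To our knowledge, simplicity was not known at any index for the full stochastic equation, nor was the finiteness of $\lambda_2$.

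Our main tool is the argument by which Mattingly and Pardoux [18] obtained densities for projections of $w$. Following Ocone [19], they express the Malliavin matrix through a backward equation, and they extract brackets from its nonadapted solution by computing quadratic variations. We apply this to $w$ together with finitely many solutions of (1.3). It allows us to alter the noise on one time interval so that the vorticity at the end barely moves, while the Jacobian is twisted in a prescribed way on an Oseledets space. A feedback then removes the remaining error. A multiple exponent turns out to be incompatible with this freedom, by Ledrappier's invariance principle [15].

Several other ingredients have earlier sources. Combining the invariance principle with holonomies follows Bonatti and Viana [5] and Avila and Viana [1]. Building a feedback from a dense range and a compact Jacobian follows [8, 13, 16]. The diagonal commutators of Section 3 come from [4], and were used for a single tangent vector in [16, 20]. The mechanism behind finiteness, namely that noise leaks mass from high to low frequencies, is that of [11, 12], although we implement it differently.

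Section 2 gives the backward representation. Section 3 states the general results and proves the nondegeneracy, using a quadratic variation lemma established in Section 4. Simplicity is proved in Section 5 and finiteness in Section 6. After some concluding remarks, three appendices collect the routine estimates.

## 2. Representation of the Malliavin derivative of the Jacobian

Let $\mathcal W$ be the space of continuous paths $[0,1]\to H^1$ starting at zero, and let $\mathbb W$ be the law of $W$ on it. The Cameron–Martin space $\mathcal H$ consists of the paths with $\dot h=\sum_{k\in\mathcal Z}q_k\eta_k\phi_k$ and $|h|^2=\sum_k\int_0^1\eta_k^2\,dt<\infty$.

Equation (1.1) is solved path by path after subtracting $W$. For the solution with $w(0)=\zeta$ we write
$$
\Phi(W,\zeta)=w(1),\qquad A(W,\zeta)=D_\zeta\Phi=J_{0,1}.
$$
The map $\Phi$ is smooth (Lemma A.1). The derivative in $W$ along $h$ is denoted by $\partial_h$.

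Fix $W\in C([0,1];\mathcal S)$ and $\zeta,v_1,\dots,v_K\in H$, and put $\rho_i(t)=J_{0,t}v_i$. Given terminal values in $H$ at time one, let $\alpha,\beta_1,\dots,\beta_K$ solve the backward system
$$
-\partial_t\beta_i=\nu\Delta\beta_i-L_w^*\beta_i,\qquad
-\partial_t\alpha=\nu\Delta\alpha-L_w^*\alpha-\sum_iL_{\rho_i}^*\beta_i. \tag{2.1}
$$

**Proposition 2.1.** *For every $h\in\mathcal H$,*
$$
\langle\alpha(1),\partial_h\Phi\rangle+\sum_i\langle\beta_i(1),\partial_hA\,v_i\rangle=\int_0^1\langle\alpha(t),\dot h(t)\rangle\,dt .
$$

*Proof.* The variations $u=\partial_hw$ and $r_i=\partial_h\rho_i$ start at zero and solve
$$
\partial_tu=\nu\Delta u-L_wu+\dot h,\qquad \partial_tr_i=\nu\Delta r_i-L_wr_i-L_{\rho_i}u. \tag{2.2}
$$
By (A.1), the solutions of (2.1) and (2.2) lie in $C([0,1];H)\cap L^2(0,1;H^1)$ and have time derivatives in $L^2(0,1;H^{-1})$. We may therefore differentiate $\langle\alpha,u\rangle+\sum_i\langle\beta_i,r_i\rangle$. Everything cancels except $\langle\alpha,\dot h\rangle$. ∎

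Thus the Malliavin quadratic form of $(w,\rho_1,\dots,\rho_K)$ at time one is $\sum_kq_k^2\int_0^1\langle\alpha,\phi_k\rangle^2dt$.

## 3. Hypoellipticity

### 3.1. Assumptions and main results

We compute in the complex basis $e_k=e^{ik\cdot x}$, write $v=\sum\hat v(k)e_k$, and abbreviate $L_j=L_{e_j}$. Then
$$
L_je_k=c(j,k)e_{j+k},\qquad c(j,k)=(j^\perp\cdot k)\big(|j|^{-2}-|k|^{-2}\big).
$$

**Assumption 3.1.** The set $\mathcal Z$ is symmetric, generates the group $\mathbb Z^2$, and contains two vectors of different lengths.

Under this assumption, every element of $\mathbb Z^2_0$ can be reached from $\mathcal Z$ by repeatedly forming sums $j+k$ with $c(j,k)\ne0$. This is proved in [8] and recalled in [18, Section 3.1].

**Theorem 3.2.** *Under (1.2) and Assumption 3.1, every finite Lyapunov exponent is simple.*

**Theorem 3.3.** *Assume (1.2), and suppose that $q_k\ge ce^{-C|k|}$ for some $c,C>0$ and all $k\in\mathbb Z^2_0$. Then every Lyapunov exponent is finite. Consequently $\lambda_1>\lambda_2>\cdots$.*

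The following proposition is the nondegeneracy needed for Theorem 3.2. The set $\mathcal W_*$, of full measure, is defined in Section 4.

**Proposition 3.4.** *Suppose Assumption 3.1 holds. Let $W\in\mathcal W_*$ and $\zeta\in H$, and let $v_1,\dots,v_K\in H$ be linearly independent. Then the map*
$$
h\mapsto(\partial_h\Phi,\ \partial_hA\,v_1,\dots,\partial_hA\,v_K)
$$
*from $\mathcal H$ to the product of $K+1$ copies of $H$ has dense range.*

### 3.2. Proof of Proposition 3.4

Take terminal data in (2.1) orthogonal to the range. By Proposition 2.1,
$$
\langle\alpha(t),e_k\rangle=0\qquad\text{for }k\in\mathcal Z,\ 0<t<1. \tag{3.1}
$$
We must show that the terminal data vanish. For a continuous linear operator $M$ on the complexification of $\mathcal S$, set
$$
\tau(M)(t)=\sum_i\langle\beta_i(t),M\rho_i(t)\rangle,\qquad \mathfrak n=\{M:\tau(M)\equiv0\text{ on }(0,1)\}.
$$

**Lemma 3.5.** *We have $\alpha\equiv0$. The space $\mathfrak n$ contains every $L_j$, and it is stable under commutation with every $L_j$ and with $\Delta$.*

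*Proof.* Put $y=(w,\rho_1,\dots,\rho_K)$ and $U=(\alpha,\beta_1,\dots,\beta_K)$. Then $dy=F(y)\,dt+(dW,0)$ and $U'=-DF(y)^*U$, where $F$ is a polynomial vector field on $\mathcal S^{K+1}$. Both $y-(W,0)$ and $U$ are $C^1$ on $(0,1)$ with values in $\mathcal S^{K+1}$.

Let $\mathcal N$ be the space of continuous polynomial vector fields $G$, with complex coefficients, such that $\langle U,G(y)\rangle\equiv0$. We use the bracket $[X,G]=DG\,X-DX\,G$. For $G\in\mathcal N$, apply Lemma 4.1 to
$$
P(t,\xi)=\big\langle U(t),\,G\big(y(t)+(\xi-W(t),0)\big)\big\rangle .
$$
Its first conclusion gives $[(e_k,0),G]\in\mathcal N$ for $k\in\mathcal Z$. Its second gives $[F,G]\in\mathcal N$.

By the Jacobi identity, $[\mathfrak g,\mathcal N]\subset\mathcal N$, where $\mathfrak g$ is the Lie algebra generated by $F$ and the constant fields $(e_k,0)$, $k\in\mathcal Z$. Hence $\mathfrak g\cap\mathcal N$ is an ideal of $\mathfrak g$. By (3.1), it contains these constant fields.

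For an operator $M$, write $\tilde M$ for the linear field $(Mw,M\rho_1,\dots,M\rho_K)$. Then
$$
[(e_j,0),F]=-\nu|j|^2(e_j,0)-\tilde L_j,\qquad [(e_k,0),\tilde L_j]=c(j,k)(e_{j+k},0).
$$
By Assumption 3.1, the ideal contains $(e_j,0)$ and $\tilde L_j$ for all $j\in\mathbb Z^2_0$. In particular $\alpha\equiv0$, so that $\tilde M\in\mathcal N$ exactly when $M\in\mathfrak n$. This proves the assertions about $L_j$.

Finally, for $M\in\mathfrak n$,
$$
0=\frac d{dt}\tau(M)=\nu\,\tau([M,\Delta])-\sum_j\hat w(j)\,\tau([M,L_j])=\nu\,\tau([M,\Delta]).\qquad∎
$$

The operator $D_j=[L_j,L_{-j}]$ is diagonal in the basis $e_k$. Its entries vanish at $k=\pm j$, and otherwise equal
$$
D_j(k)=(j^\perp\cdot k)^2\big(|j|^{-2}-|k|^{-2}\big)\big(|k-j|^{-2}-|k+j|^{-2}\big). \tag{3.2}
$$
For fixed $j$ they are bounded and odd in $k$.

**Lemma 3.6.** *Fix $\ell\ne0$. For $k\ne0,-\ell$, put $g_j(k)=D_j(k+\ell)-D_j(k)$. Then $g_j(k)=g_j(k')$ for all $j$ if and only if $k'\in\{k,-k-\ell\}$.*

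*Proof.* We first show that the functions $j\mapsto D_j(k)$, $k\in\mathbb Z^2_+$, are linearly independent. A finite linear relation among them is an identity between rational functions of $j\in\mathbb C^2$, where $|j|^2$ means $j_1^2+j_2^2$. Multiply it by $|j-k|^2$ and restrict it to the complex line $j=k+s(1,i)$. On this line $|j-k|^2$ vanishes identically, while the other denominators do not. Neither do $j^\perp\cdot k$ and $|j|^2-|k|^2$. So the coefficient of $D_j(k)$ is zero.

Now $g_j(k)=D_j(k+\ell)+D_j(-k)$, and the two terms cannot cancel because $\ell\neq0$. By linear independence and oddness, the function $j\mapsto g_j(k)$ determines, and is determined by, the unordered pair $\{k+\ell,-k\}$. ∎

Let $E_{b,a}$ be the operator sending $e_a$ to $e_b$ and the other basis vectors to zero. Put $R_{b,a}=\tau(E_{b,a})$. At each time these numbers decay rapidly in $(a,b)$.

**Lemma 3.7.** *Every $E_{b,a}$ belongs to $\mathfrak n$.*

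*Proof.* Fix $\ell\neq 0$ and a time, and put $z_k=c(\ell,k)R_{k+\ell,k}$. By Lemma 3.5 we may commute $L_\ell$ with any number of the $D_j$, and then with $\Delta$, without leaving $\mathfrak n$. Hence, for every finite product $p$ of the functions $g_j$,
$$
\sum_kp(k)\,z_k=0,\qquad \sum_kp(k)\big(|k+\ell|^2-|k|^2\big)z_k=0 .
$$
Push each of these two summable sequences forward by the map $k\mapsto(g_j(k))_j$. This gives two complex measures on a compact product of intervals, all of whose moments vanish. By Stone–Weierstrass, both measures are zero.

By Lemma 3.6, each sequence therefore sums to zero over every set $\{k,-k-\ell\}$. The factor $|k+\ell|^2-|k|^2$ has opposite values at these two points. So $z_k=0$ whenever $|k+\ell|\ne|k|$. We have shown that $E_{b,a}\in\mathfrak n$ if
$$
|a|\ne|b|,\qquad b^\perp\cdot a\ne0,\qquad |b-a|\ne|a|. \tag{3.3}
$$

For the remaining pairs we use the identity
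$$
[L_j,E_{b-j,a}]=c(j,b-j)E_{b,a}-c(j,a-j)E_{b-j,a-j}. \tag{3.4}
$$
Suppose $b\ne a$. For $j$ outside finitely many lines and circles, $c(j,b-j)\neq0$ and both pairs $(b-j,a)$ and $(b-j,a-j)$ satisfy (3.3). Hence $E_{b,a}\in\mathfrak n$.

If $b=a$, then (3.4) now gives $R_{a,a}=R_{a-j,a-j}$ whenever $c(j,a-j)\ne0$. Letting $|j|\to\infty$ yields $R_{a,a}=0$. ∎

Lemma 3.7 says that $\sum_i\beta_i(t)\otimes\rho_i(t)=0$. The $\rho_i(t)$ are linearly independent because $J_{0,t}$ is injective. So all the $\beta_i$ vanish on $(0,1)$, as does $\alpha$. By continuity the terminal data vanish, and Proposition 3.4 is proved. ∎

## 4. A quadratic variation lemma

The lemma below is a polynomial form of Lemma 4.1 of [18]. Related extensions appear in [2, 10]. Write $\Delta_i$ for the increment over the $i$th dyadic interval $[t_i,t_{i+1}]$ of length $2^{-n}$.

Let $\mathcal W_*$ be the set of paths in $C([0,1];\mathcal S)$ that take values in the closed span of the forced modes and satisfy
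$$
\sup_n\sum_i\|\Delta_iW\|_s^2<\infty,\qquad \sum_{t_i<t}\Delta_iW\,\Delta_iW_k\longrightarrow t\,q_k\phi_k\ \text{ in }H^s, \tag{4.1}
$$
for all integers $s$, all $k\in\mathcal Z$ and all dyadic $t$. Both sums have constant mean and variance $O(2^{-n})$ for large $n$. So $\mathbb W(\mathcal W_*)=1$ by the Borel–Cantelli lemma.

**Lemma 4.1.** *Let $W\in\mathcal W_*$. Let $P(t,\xi)$ be a continuous polynomial in $\xi\in H^s$ whose coefficients are $C^1$ in $t\in(0,1)$, and which may depend on $W$ in any way. If $P(t,W(t))\equiv0$, then*
$$
D_\xi P(t,W(t))\phi_k\equiv0\quad(k\in\mathcal Z),\qquad (\partial_tP)(t,W(t))\equiv0 .
$$

*Proof.* Let $Y(t)=D_\xi P(t,W(t))$, and let $I$ be a closed dyadic interval inside $(0,1)$. On $I$, Taylor's formula gives
$$
0=Y(t_i)\Delta_iW+O\big(2^{-n}+\|\Delta_iW\|_s^2\big).
$$
Multiply by $\Delta_iW_k$ and sum over $I$. The remainder tends to zero by (4.1) and the continuity of $W_k$. The main term tends to $q_k\int_IY\phi_k\,dt$. Indeed, this follows from (4.1) for step functions, and then for continuous $Y$ because $\sum_i\|\Delta_iW\|_s|\Delta_iW_k|$ is bounded. As $I$ is arbitrary, $Y\phi_k\equiv0$.

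By iteration, all derivatives of $P(t,\cdot)$ in forced directions vanish at $W(t)$. Since $P$ is a polynomial, $P(t,W(t'))=0$ for all $t$ and $t'$. Differentiate in $t$ and set $t'=t$. ∎

## 5. Simplicity

Let $(\Omega,\mathbb P)$ be the space of stationary two-sided sequences $\omega=(W_n,\zeta_n)_{n\in\mathbb Z}$, where $\zeta_{n+1}=\Phi(W_n,\zeta_n)$ and $\zeta_n$ has law $\mu$. The shift $\theta$ is invertible and ergodic. The *past* is the $\sigma$-field $\mathcal F^-$ generated by the $W_n$, $n<0$, and the $\zeta_n$, $n\le0$. The paths $W_0,W_1,\dots$ have law $\mathbb W$, and are independent of each other and of the past.

Suppose, for a contradiction, that a finite exponent has multiplicity $d\ge2$:
$$
\lambda_r>\lambda_{r+1}=\dots=\lambda_{r+d}>\lambda_{r+d+1},
$$
where $r\ge0$ and $\lambda_0=\infty$. The operators $A$ are compact and injective, so the multiplicative ergodic theorem of [17] applies. Let $V^1\subset V^2$ be the sums of the Oseledets spaces of the first $r$ and the first $r+d$ exponents. They are characterized by growth along backward orbits, and hence are $\mathcal F^-$-measurable.

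We move the multiple exponent to the top of the spectrum by setting
$$
\mathcal A_n=e^{-(\lambda_1+\dots+\lambda_{r+1})}\textstyle\bigwedge^{r+1}A(W_n,\zeta_n),\qquad \mathcal A_{i,n}=\mathcal A_{n-1}\cdots\mathcal A_i .
$$
This cocycle has top exponent $0$, with $d$-dimensional Oseledets space
$$
E(\omega)=\big(\textstyle\bigwedge^rV^1\big)\wedge V^2\cong V^2/V^1 .
$$
We identify $E(\omega)$ with $\mathbb R^d$ through an $\mathcal F^-$-measurable orthonormal frame. Let $P_n$ be the projection onto $E(\theta^n\omega)$ along the slower directions.

Fix $\gamma\in(0,\frac12)$ such that the other exponents of this cocycle are less than $-\gamma$, and put $\epsilon=\gamma/10$. By Appendix B, there is an almost surely finite $C(\omega)$ such that, for $0\le i\le n$,
$$
\|\mathcal A_{i,n}\|\le Ce^{\epsilon n},\qquad \|\mathcal A_{i,n}(1-P_i)\|\le Ce^{\epsilon n-\gamma(n-i)},\qquad \|(\mathcal A_{0,n}|_E)^{-1}P_n\|\le Ce^{\epsilon n}. \tag{5.1}
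$$

### 5.1. An invariant family of measures

We use the following theorem of Ledrappier [15]; see also [1].

**Invariance principle.** *Let $T$ be an invertible measure preserving map of a Lebesgue probability space, and let $M$ be a $GL_d$-valued function with $\log\|M^{\pm1}\|$ integrable. Let $\mathcal B$ be a $\sigma$-field such that $T^{-1}\mathcal B\subset\mathcal B$, the $\sigma$-fields $T^n\mathcal B$ generate, and $M$ is $\mathcal B$-measurable. Suppose that all the Lyapunov exponents of $M$ coincide. Then every measurable family of probability measures on $\mathbb{RP}^{d-1}$ satisfying $M(\omega)_*m_\omega=m_{T\omega}$ is $\mathcal B$-measurable, up to null sets.*

Each Euclidean norm on $E$ determines a uniform probability measure on the projective space. Let $\sigma_n(\omega)$ be the one determined by $v\mapsto\|\mathcal A_{0,n}v\|$, and set $\bar\sigma_n=\frac1n\sum_{i<n}\sigma_i$. By weak-$*$ compactness there are a subsequence and a family of probability measures $m_\omega$ such that
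$$
\mathbb E\int\varphi(\omega,\cdot)\,d\bar\sigma_n(\omega)\longrightarrow\mathbb E\int\varphi(\omega,\cdot)\,dm_\omega\qquad\text{for all }\varphi\in L^1\big(\Omega;C(\mathbb{RP}^{d-1})\big). \tag{5.2}
$$

**Lemma 5.1.** *The family $m_\omega$ is $\mathcal F^-$-measurable.*

*Proof.* Since $(\mathcal A_0)_*\sigma_{n+1}(\omega)=\sigma_n(\theta\omega)$, we have $(\mathcal A_0)_*m_\omega=m_{\theta\omega}$. Apply the invariance principle with $T=\theta^{-1}$, $\mathcal B=\mathcal F^-$, and $M(\omega)$ the inverse of $\mathcal A_{-1}:E(\theta^{-1}\omega)\to E(\omega)$.

Only integrability needs checking. The function $\log^+\|\mathcal A_0\|$ is integrable by Lemma A.1. The function $\log|\det\mathcal A_0|_E|$ has an integrable positive part and its ergodic averages tend to $0$, so it is integrable. The inverse is then controlled by $\|G^{-1}\|\le\|G\|^{d-1}/|\det G|$. ∎

### 5.2. A coupling

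**Proposition 5.2.** *There are a constant $C_0$ and an almost surely finite $C_1(\omega)$ with the following property. For every $h\in\mathcal H$ and $t\in(0,1)$, there is, on an extension of $\Omega$, a sequence $\tilde\omega$ with law $\mathbb P$ and with the same past as $\omega$. Outside an event of probability at most $(|h|+C_0)t$, it satisfies:*

1. *$\tilde W_0=W_0+th$;*
2. *if $\|\tilde\zeta_1-\zeta_1\|\le t/C_1$, then $\|\tilde{\mathcal A}_n-\mathcal A_n\|\le C_1e^{-n}\|\tilde\zeta_1-\zeta_1\|$ for all $n\ge1$.*

*Proof.* **The feedback.** Let $\kappa=e^{-10}/2$, and let $\Gamma$ be the bound from Lemma A.1. For $W\in\mathcal W_*$, the operator $D_W\Phi:\mathcal H\to H$ has dense range and $A$ is compact. So there is a finite rank operator $R:H\to\mathcal H$ with
$$
\|A+D_W\Phi\,R\|<\kappa .
$$
For this $R$, the inequality persists on a product of open balls around $(W,\zeta)$. Choose finitely many such products, say $N$, whose union $O$ satisfies
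$$
(\mathbb W\otimes\mu)(O)\ge\tfrac12,\qquad \int_{O^c}\log(2\Gamma)\,d(\mathbb W\otimes\mu)\le1 .
$$
Let $R(W,\zeta)$ be the operator attached to the first product containing $(W,\zeta)$, and let it be zero off $O$. The function $a=\|A+D_W\Phi\,R\|+\kappa$ then satisfies $\mathbb E\log a\le-4$.

Set $W_0'=W_0+th$, $\zeta_0'=\zeta_0$ and $\zeta'_{n+1}=\Phi(W'_n,\zeta'_n)$. With $\delta_n=\zeta_n'-\zeta_n$, put
$$
W_n'=W_n+\mathbf 1_{\{\|\delta_n\|\le te^{-n}\}}\,R(W_n,\zeta_n)\delta_n,\qquad n\ge1 .
$$
Write $a_n$ and $\Gamma_n$ for the values at $(W_n,\zeta_n)$. By Taylor's formula there is a constant $c\in(0,1)$ such that
$$
\|\delta_{n+1}\|\le a_n\|\delta_n\|,\qquad \|\mathcal A_n'-\mathcal A_n\|\le c^{-1}\Gamma_n^{r+1}\|\delta_n\|,
$$
provided that $\Gamma_n\|\delta_n\|\le c$ and the indicator equals one. By the ergodic theorem,
$$
C_1=c^{-1}\sup_{n\ge1}\ \Gamma_n^{r+1}e^{2n}\prod_{1\le i<n}a_i
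$$
is almost surely finite. If $\|\delta_1\|\le t/C_1$, an induction shows that both provisos hold at every step. This gives property 2 for the primed sequence.

**Correcting the law.** Translation by $h'\in\mathcal H$ changes $\mathbb W$ by at most $|h'|$ in total variation. Moreover $\mathbb W(S\triangle(S+h'))\le|h'|$ for every convex Borel set $S$, because $S$ meets each line parallel to $h'$ in an interval.

Given the history before step $n\ge1$, the path $W_n'$ is obtained from $W_n$ by a translation of norm at most $Cte^{-n}$. This translation is constant on each of at most $N+1$ sets, and each set is a Boolean combination of $N$ balls. So the conditional law of $W_n'$ is within $C(N+1)^2te^{-n}$ of $\mathbb W$. At step zero the distance is at most $t|h|$.

At each step use a maximal coupling to choose $\tilde W_n$ with conditional law exactly $\mathbb W$, equal to $W_n'$ except with these probabilities. The $\tilde W_n$ are independent of each other and of the past, so the sequence $\tilde\omega$ that they generate has law $\mathbb P$. Summing over $n$ completes the proof. ∎

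### 5.3. The holonomy

The next lemma is a version of Ruelle's perturbation theorem [22].

**Lemma 5.3.** *There is an almost surely finite $C_2(\omega)$ with the following property. Suppose that $\|\tilde{\mathcal A}_0-\mathcal A_0\|\le1$ and that $\|\tilde{\mathcal A}_n-\mathcal A_n\|\le\varrho e^{-n}$ for $n\ge1$, where $\varrho\le1$. Then there is a linear map $\Theta:E\to E$ such that*
$$
\big\|\Theta-(\mathcal A_0|_E)^{-1}P_1\tilde{\mathcal A}_0|_E\big\|\le C_2\varrho .
$$
*If $\Theta$ is invertible, then $\|\tilde{\mathcal A}_{0,n}v\|/\|\mathcal A_{0,n}\Theta v\|\to1$ uniformly in $v\in E\setminus\{0\}$.*

*Proof.* Constants here depend only on $\omega$. For a unit vector $v\in E$, the sequence $y_n=\tilde{\mathcal A}_{0,n}v$ satisfies
$$
y_n=\mathcal A_{1,n}y_1+\sum_{i=1}^{n-1}\mathcal A_{i+1,n}(\tilde{\mathcal A}_i-\mathcal A_i)y_i .
$$
The first bound in (5.1) and Gronwall's lemma give $\|y_n\|\le Ce^{\epsilon n}$. The second then gives $\|(1-P_n)y_n\|\le Ce^{(\epsilon-\gamma)n}$.

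Put $\Theta_nv=(\mathcal A_{0,n}|_E)^{-1}P_ny_n$. By the third bound,
$$
\|\Theta_{n+1}v-\Theta_nv\|=\big\|(\mathcal A_{0,n+1}|_E)^{-1}P_{n+1}(\tilde{\mathcal A}_n-\mathcal A_n)y_n\big\|\le C\varrho e^{-(1-2\epsilon)n}.
$$
Hence $\Theta=\lim\Theta_n$ exists and is within $C\varrho$ of $\Theta_1$. Moreover $y_n=\mathcal A_{0,n}\Theta v+O(e^{(\epsilon-\gamma)n})$, whereas $\|\mathcal A_{0,n}\Theta v\|\ge C^{-1}e^{-\epsilon n}\|\Theta v\|$. ∎

### 5.4. Proof of Theorem 3.2

Since $d\ge2$, no probability measure on $\mathbb{RP}^{d-1}$ is invariant under $SL_d$. The stabilizer of $m_\omega$ is therefore a closed subgroup of $GL_d$ whose Lie algebra is a proper subspace. Take a rational matrix $M$ at distance greater than one from this subspace. Then, for some $t_0>0$,
$$
\text{no }G\text{ with }\|G-1-tM\|\le t\text{ for some }t\in(0,t_0]\text{ preserves }m_\omega. \tag{5.3}
$$
Otherwise a limit point of $(G-1)/t$ would lie in the Lie algebra, within distance one of $M$.

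By countability, we can fix $M$, $t_0$ and $Q\ge1$ such that, on an event of positive probability, (5.3) holds and
$$
C_1,\quad C_2,\quad \|(\mathcal A_0|_E)^{-1}P_1\|\ \le\ Q .
$$
Put $\eta=1/(2Q^2)$.

Lift $M$ from $V^2/V^1$ to an endomorphism $M'$ of $V^2$ that vanishes on $V^1$. If $\partial_hA=AM'$ on $V^2$, then $\partial_h\mathcal A_0=\mathcal A_0M$ on $E$. Applying Proposition 3.4 to a basis of $V^2$, we find, for almost every $\omega$, some $h\in\mathcal H$ with
$$
\|\partial_h\Phi(W_0,\zeta_0)\|<\eta,\qquad \big\|\partial_h\mathcal A_0|_E-\mathcal A_0M\big\|<\eta. \tag{5.4}
$$
These are open conditions on $h$, and $\mathcal H$ is separable. So one deterministic $h$ satisfies (5.4) on a subevent of probability $p>0$.

Apply Proposition 5.2 with this $h$. If $t$ is small enough, there is an event $\mathcal E$ of probability at least $p/2$ on which all the preceding properties hold, both conclusions of that proposition hold, and
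$$
\|\tilde\zeta_1-\zeta_1\|\le\eta t,\qquad \big\|\tilde{\mathcal A}_0|_E-\mathcal A_0(1+tM)\big\|\le\eta t,\qquad \|\tilde{\mathcal A}_0-\mathcal A_0\|\le1 .
$$
On $\mathcal E$, Lemma 5.3 applies with $\varrho=Q\eta t$. It yields
$$
\|\Theta-1-tM\|\le Q\eta t+Q^2\eta t\le t. \tag{5.5}
$$
For small $t$, this makes $\Theta$ invertible.

The sequences $\omega$ and $\tilde\omega$ have the same past, so they have the same space $E$. If the ratio of two Euclidean norms is uniformly close to one, their uniform measures are close in total variation. Lemma 5.3 therefore gives
$$
\Theta_*\bar\sigma_n(\tilde\omega)-\bar\sigma_n(\omega)\longrightarrow0\quad\text{in total variation on }\mathcal E .
$$
Test this against $Y\varphi$, where $\varphi\in C(\mathbb{RP}^{d-1})$ and $Y$ is a bounded random variable supported in $\mathcal E$. Both sequences have law $\mathbb P$. So we may apply (5.2) to $\mathbb E[Y\,\varphi\circ\Theta\mid\tilde\omega]$ in the first term, and to $\mathbb E[Y\mid\omega]\,\varphi$ in the second. It follows that $\Theta_*m_{\tilde\omega}=m_\omega$ almost surely on $\mathcal E$.

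By Lemma 5.1, $m_{\tilde\omega}=m_\omega$. Thus $\Theta$ preserves $m_\omega$, which contradicts (5.3) and (5.5). ∎

## 6. Finiteness

Throughout this section $q_k\ge ce^{-C|k|}$. We show that a volume element lying at very high frequency is unlikely to contract as fast as the heat equation would contract it.

### 6.1. The Dirichlet trace

For a $K$-dimensional subspace $V\subset H^1$ with orthonormal basis $(\rho_i)$, set $\mathcal D(V)=\sum_i\|\rho_i\|_1^2$. Then $\mathcal D(V)\ge1$ when $K\ge1$, and $\|v\|_1^2\le\mathcal D(V)\|v\|^2$ for $v\in V$. Write
$$
V_t=J_{0,t}V,\qquad \mathcal L_{s,t}=-\log\big|\det J_{s,t}|_{V_s}\big|,\qquad I_{s,t}=\int_s^t(1+\|w\|_1^2)\,dt' .
$$
Thus $\mathcal L_{s,t}$ is the logarithmic loss of volume. The next lemma extends to subspaces the classical estimates on Dirichlet quotients [3].

**Lemma 6.1.** *For $\eta>0$ and $0\le t-s\le2$, with constants depending also on $K$ and $\nu$,*
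$$
\mathcal D(V_t)\le C_\eta e^{\eta I_{s,t}}\mathcal D(V_s), \tag{6.1}
$$
$$
\frac\nu2\int_s^t\mathcal D(V_{t'})\,dt'-CI_{s,t}\ \le\ \mathcal L_{s,t}\ \le\ 2\nu\int_s^t\mathcal D(V_{t'})\,dt'+CI_{s,t}. \tag{6.2}
$$

*Proof.* Let $(\rho_i)$ be an orthonormal basis of $V_t$, and let $\Pi$ be the orthogonal projection onto $V_t^\perp$. Then
$$
\mathcal D'=-2\nu\sum_i\|\Pi\Delta\rho_i\|^2+2\sum_i\langle\Pi\Delta\rho_i,L_w\rho_i\rangle .
$$
Split $\mathcal Kw=u_-+u_+$ into the frequencies below and above a cutoff $\Lambda$.

The matrix $\langle\Delta\rho_i,\rho_l\rangle$ is symmetric and $\langle\rho_l,u_-\cdot\nabla\rho_i\rangle$ is antisymmetric. So $\Pi$ can be dropped from the terms containing $u_-$. After an integration by parts, these terms are at most $C\|\nabla u_-\|_\infty\mathcal D\le C_\Lambda\|w\|\mathcal D$.

For the other terms we use Young's inequality, together with $\|u_+\|_\infty\le C\Lambda^{-1}\|w\|_1$ and $\|\mathcal K\rho_i\|_\infty^2\le C\|\rho_i\|_1$. This gives
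$$
\mathcal D'\le C_\Lambda\|w\|\,\mathcal D+C\|w\|_1^2\big(\Lambda^{-2}\mathcal D+\mathcal D^{1/2}\big).
$$
For large $\Lambda$, the right side is at most $(\eta\|w\|_1^2+C_\eta)(\mathcal D+C_\eta)$. This proves (6.1).

Finally, $\partial_t\mathcal L_{s,t}=\nu\mathcal D+\sum_i\langle B(\rho_i,w),\rho_i\rangle$. The sum is bounded in absolute value by $C\mathcal D^{1/4}\|w\|_1\le\frac\nu2\mathcal D+C(1+\|w\|_1^2)$, which proves (6.2). ∎

### 6.2. The chance of a large loss of volume

**Proposition 6.2.** *Fix $K\ge1$, $R<\infty$ and a compact set $\mathcal C\subset\mathcal S$. Consider initial data $\zeta\in\mathcal C$ and subspaces $V\subset V'$ of dimensions $K-1$ and $K$, with $\mathcal D(V)\le R$ and $\mathcal D(V')\le N$. Uniformly over these choices, the loss of volume of $V'$ satisfies*
$$
\mathbb W\big(\mathcal L_{0,1}>N^{3/4}\big)\longrightarrow0\qquad\text{as }N\to\infty .
$$

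*Proof.* Suppose this fails along a sequence indexed by $n$, with $N=N_n\to\infty$. We pass to subsequences freely. We may assume that $\zeta_n\to\zeta$ in $\mathcal S$, and that orthonormal bases $(v_i^n)_{i<K}$ of $V_n$ converge in $H$ to a basis $(v_i)$ of a space $V$.

Choose $v^n\in V_n'$ orthogonal to $V_n$ in $H^{-8}$, with $\|v^n\|_{-8}=1$. Interpolation and the bound $\|v^n\|_1^2\le N\|v^n\|^2$ give $\|v^n\|\le N^4$. Define
$$
F_n(W)=Av_1^n\wedge\dots\wedge Av_{K-1}^n\wedge Av^n,\qquad A=A(W,\zeta_n).
$$
Since $e^{-\mathcal L_{0,1}}\ge N^{-4}\|F_n\|$, there is $p>0$ such that, for large $n$,
$$
\mathbb W\big(\|F_n\|\le\exp(-N^{0.7})\big)\ge p. \tag{6.3}
$$

Let $v$ be the weak limit of $v^n$ in $H^{-8}$. It is orthogonal to $V$ in that space. If $v\ne0$, then Lemma A.1(iii) shows that $F_n(W)$ has a nonzero limit for every spatially smooth $W$, contradicting (6.3). So $v=0$.

**Step 1: choice of a forced mode.** Let $a=a_n$ maximize $|k|^{-6}|\hat v^n(k)|$, and put $\chi_n=|\hat v^n(a)|$. The normalization of $v^n$ gives $\chi_n\ge c|a|^6$. Since $v=0$ and $\chi_n\le CN^4$, we have
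$$
|a|\to\infty,\qquad |a|\le CN^{2/3}.
$$
We may assume that $a/|a|\to e$ and that $\hat v^n(a+k)/\chi_n\to\vartheta(k)$ for each $k\in\mathbb Z^2$. By maximality, $|\vartheta(k)|\le1=|\vartheta(0)|$.

For $b\in\mathbb Z^2$, set
$$
Y_b=\sum_y(y^\perp\cdot e)(y\cdot e)\,\vartheta(y-b)\,e_y .
$$
These distributions are bounded in $H^{-8}$, uniformly in $b$. Their coefficients at $y=b$ are unbounded in $b$. Hence they cannot all lie in the complexification of the finite dimensional space $V\subset H$. Fix $b$ such that the real or the imaginary part of $Y_b$, which we call $Y$, is not in $V$.

Put $j=b-a$. Let $\phi$ be $\cos(j\cdot x)$ in the first case and $\sin(j\cdot x)$ in the second, and let $q$ be its amplitude in (1.2). Define a unit vector $h_n\in\mathcal H$ and a number $\varrho_n$ by
$$
\dot h_n=q\,|a|\,\mathbf 1_{[0,|a|^{-2}]}\,\phi,\qquad \varrho_n=q\,\chi_n|a|^{-5}.
$$
By (1.2), $h_n\to0$ in $C([0,1];\mathcal S)$. Also
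$$
\varrho_n\ge cq|a|\ge c\exp(-CN^{2/3}). \tag{6.4}
$$

**Step 2: the derivative along $h_n$.** We claim that there is a constant $c_*\ne0$ such that, whenever $W_n\to W$ in $C([0,1];\mathcal S)$ and $\psi\in\mathcal S$,
$$
\varrho_n^{-1}\big\langle\partial_{h_n}A(W_n,\zeta_n)v^n,\psi\big\rangle\longrightarrow c_*\langle A(W,\zeta)Y,\psi\rangle. \tag{6.5}
$$
It suffices to prove this with $\phi$ replaced by $e_j$ and $Y$ by $Y_b$, and then to take real or imaginary parts. Along the $n$th trajectory, set
$$
u(t)=|a|^2\int_0^{t\wedge|a|^{-2}}J_{s,t}e_j\,ds,\qquad \rho(t)=\chi_n^{-1}J_{0,t}v^n,\qquad \beta(t)=J_{t,1}^*\psi .
$$
Rescale time by $t=\tau/|a|^2$. By (2.2), the left side of (6.5) equals
$$
-\int_0^{|a|^2}\sum_{l,k}|a|^2c(l,k)\,\hat u(l)\,\hat\rho(k)\,\langle\beta,e_{l+k}\rangle\,d\tau. \tag{6.6}
$$

We first dominate the integrand. Write $\langle k\rangle=1+|k|$ and $y=l+k$. Lemma C.1, with the weights $\langle l-j\rangle^{m}$ and $|k|^{-6}$, gives for every $m$
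$$
|\hat u(l)|\le C_m\langle l-j\rangle^{-m},\qquad |\hat\rho(k)|\le C\big(|k|/|a|\big)^6\min\big(1,(|k|^2t)^{-3/2}\big).
$$
We also have $|\langle\beta,e_y\rangle|\le C_m\langle y\rangle^{-m}$ and $|c(l,k)|\le2|y|^2/(|l||k|)$. The ratio of any two of $|a|,|l|,|k|$ is at most $C\langle y\rangle\langle l-j\rangle$. The summand in (6.6) is therefore bounded by
$$
C_m\big(\langle y\rangle\langle l-j\rangle\big)^{13-m}\min(1,\tau^{-3/2}),
$$
which is summable in $(y,l-j)$ and integrable in $\tau$.

Now fix $\tau$, $y$ and $l-j$. By (C.1), $J_{s,t}$ may be replaced by the heat semigroup in the limit. Thus $\hat u(l)\to0$ if $l\ne j$, while
$$
\hat u(j)\to\int_0^{\tau\wedge1}e^{-\nu(\tau-\tau')}d\tau',\qquad \hat\rho(y-j)\to e^{-\nu\tau}\vartheta(y-b).
$$
A direct computation gives $|a|^2c(j,y-j)\to2(y^\perp\cdot e)(y\cdot e)$. Finally, $\beta(t)\to A(W,\zeta)^*\psi$. Dominated convergence proves (6.5), with $c_*<0$.

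**Step 3: conclusion.** Decompose the noise as $W^\perp+zh_n$, where $z$ is a standard normal variable independent of $W^\perp$. By (6.3), tightness and Fubini's theorem, there are paths $W_n$ in a fixed compact subset of $C([0,1];\mathcal S)$, and a constant $Z$, such that the set
$$
\big\{|z|\le Z:\ \|F_n(W_n+zh_n)\|\le\exp(-N^{0.7})\big\} \tag{6.7}
$$
has Lebesgue measure at least $p/2$. We may assume that $W_n\to W$.

Since $Y\notin V$ and $A=A(W,\zeta)$ is injective on $H^{-8}$, there is a wedge product $\Psi$ of $K$ smooth functions with
$$
\langle Av_1\wedge\dots\wedge Av_{K-1}\wedge AY,\ \Psi\rangle\ne0 .
$$
Consider $G_n(z)=\varrho_n^{-1}\langle F_n(W_n+zh_n),\Psi\rangle$. The terms of $G_n'$ in which the derivative falls on some $Av_i^n$ are $O(q/\varrho_n)=O(|a|^{-1})$. Indeed, $\|h_n\|_{\mathcal W}\le Cq$ and $\|Av^n\|\le C$. The remaining term is governed by (6.5), which applies to $W_n+z_nh_n$ for any bounded sequence $z_n$.

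Hence $G_n'$ converges to a nonzero constant, uniformly on $[-Z,Z]$. The set (6.7) thus has measure at most $C\varrho_n^{-1}\exp(-N^{0.7})$. This tends to zero by (6.4), a contradiction. ∎

### 6.3. Proof of Theorem 3.3

Fix $K$, and transport a flag $V^1\subset\dots\subset V^K\subset H^1$, with $\dim V^i=i$, by the Jacobian. With $\kappa_0$ as in (A.2) and $\kappa=\kappa_0/4$, define
$$
\mathcal U(t)=e^{\kappa\|w(t)\|^2}\prod_{i=1}^K\mathcal D(V^i_t).
$$
We claim that, for all deterministic initial data,
$$
\mathbb E\,\mathcal U(2)\le\tfrac12\,\mathcal U(0)+C. \tag{6.8}
$$

Let $X=\mathcal U(2)/\mathcal U(0)$. By (6.1) with small $\eta$, (A.2) and the Cauchy–Schwarz inequality,
$$
\mathbb EX^2\le Ce^{-c\|w(0)\|^2}.
$$
It therefore suffices to show that $X\to0$ in probability along any sequence of initial data with $\mathcal U(0)\to\infty$. This is clear if $\|w(0)\|\to\infty$.

Otherwise, pass to a subsequence along which $w(0)$ is bounded and, for some $i$,
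$$
\mathcal D(V^i_0)\to\infty,\qquad \mathcal D(V^{i-1}_0)\text{ is bounded},
$$
where $V^0=\{0\}$. At time one, $w(1)$ is tight in $\mathcal S$. By (6.1), the variables $\mathcal D(V_1^{i-1})$ and $\mathcal D(V_1^i)/\mathcal D(V_0^i)$ are also tight. Proposition 6.2 and the Markov property then show that the loss of volume of $V^i$ satisfies
$$
\mathcal L_{1,2}^+/\mathcal D(V_0^i)\to0\quad\text{in probability}.
$$
Averaging (6.1) over $s\in[1,2]$ and using (6.2), we get
$$
\mathcal D(V_2^i)\le Ce^{\eta I_{1,2}}\big(\mathcal L_{1,2}^++I_{1,2}\big).
$$
So $\mathcal D(V_2^i)/\mathcal D(V_0^i)\to0$ in probability. The other factors of $X$ are tight, and (6.8) follows.

Now start from a fixed smooth flag, with $w(0)$ of law $\mu$. By (6.8), $\sup_n\mathbb E\,\mathcal U(2n)<\infty$. Together with (6.1), (6.2) and (A.2), this shows that the expected loss of volume of $V^K$ on $[2n,2n+2]$ is bounded above, uniformly in $n$. By the subadditive ergodic theorem,
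$$
\lambda_1+\dots+\lambda_K=\lim_{n\to\infty}\frac1{2n}\,\mathbb E\log\big\|\textstyle\bigwedge^KJ_{0,2n}\big\|>-\infty .
$$
Thus all the exponents are finite. They are distinct by Theorem 3.2. ∎

## 7. Conclusion

Under the Hörmander condition, each finite exponent of (1.1) has a one dimensional Oseledets space. In particular, the unstable spectrum is simple and at most one exponent is zero. Some condition on the forcing is needed. With no forcing at all, the exponents are the numbers $-\nu|k|^2$, each of multiplicity at least four.

We have not proved finiteness when only finitely many modes are forced, because Proposition 6.2 uses the noise directly at a high frequency. Condition (1.2) excludes the power law amplitudes of [11, 16, 20]. The argument gives no lower bound on the gaps, and no information on the sign of $\lambda_1$.

## Appendix A. Estimates on the solution

The Sobolev inequalities give
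$$
\|L_ab\|_{-1}\le C\min\big(\|a\|_1\|b\|,\ \|a\|\,\|b\|_1\big). \tag{A.1}
$$

**Lemma A.1.**

(i) *The map $\Phi$ is smooth on $\mathcal W\times H$. Its first two derivatives are bounded by $\Gamma$ on the ball of radius $1/\Gamma$ about $(W,\zeta)$, where $\Gamma=C\exp\big(C\int_0^1\|w\|_1^2dt\big)\ge1$.*

(ii) *The operators $J_{0,t}$, $t>0$, are compact and injective. If $W\in C([0,1];\mathcal S)$, then $w-W$ and the solutions of (1.3) and (2.1) are $C^1$ from $(0,1)$ into $\mathcal S$. The map $\Phi$ sends bounded subsets of $C([0,1];\mathcal S)\times H$ to relatively compact subsets of $\mathcal S$.*

(iii) *For $(W,\zeta)\in C([0,1];\mathcal S)\times\mathcal S$, the solution lies in $C([0,1];\mathcal S)$ and depends continuously on the data. The operator $A$ extends to a compact injective map $H^{-s}\to H$ for every $s\ge0$, and this map is norm continuous in the data.*

(iv) *There is $\kappa_0>0$ such that, for $0<\kappa\le\kappa_0$ and $w(0)=\zeta$,*
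$$
\mathbb E\,e^{\kappa\|w(2)\|^2}\le C\exp\big(\kappa e^{-2\nu}\|\zeta\|^2\big),\qquad \mathbb E\exp\Big(\kappa\nu\int_0^2\|w\|_1^2dt\Big)\le Ce^{\kappa\|\zeta\|^2}. \tag{A.2}
$$
*Consequently $\int e^{\kappa_0\|\zeta\|^2}d\mu<\infty$, and $\log\Gamma$ is integrable for $\mathbb W\otimes\mu$.*

*Proof.* For (i), let $\mathcal X=C([0,1];H)\cap L^2(0,1;H^1)$ and $\mathcal Y=L^2(0,1;H^{-1})$. Consider the linearized equation with an initial value in $H$, a force in $\mathcal Y$ and a noise in $\mathcal W$. By (A.1) and the energy inequality, its solution operator into $\mathcal X$ has norm at most $\Gamma_0=C\exp(C\int_0^1\|w\|_1^2dt)$.

The difference $\delta$ between a nearby solution and $w$ solves this equation with the force $-B(\delta,\delta)$, whose norm in $\mathcal Y$ is at most $C\|\delta\|_{\mathcal X}^2$. The contraction principle gives a solution bounded by one, depending holomorphically on the data in a complex ball of radius $c\Gamma_0^{-2}$. Cauchy's estimates finish the proof of (i).

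Parts (ii) and (iii) are standard parabolic regularity [14], together with backward uniqueness [3]. For data in $H^{-s}$, backward uniqueness is applied on $[t,1]$ and then $t\to0$. Part (iv) follows from Itô's formula for $\|w\|^2$ and the exponential martingale inequality, as in [8] and [18, Appendix A]. ∎

## Appendix B. Bounds along a typical trajectory

We prove (5.1). The multiplicative ergodic theorem [17] gives $\|P_n\|=e^{o(n)}$ and $\|(\mathcal A_{0,n}|_E)^{-1}\|=e^{o(n)}$. This is the third bound.

For the second, the function
$$
u(\omega)=\sup_{n\ge0}\big(\log\|\mathcal A_{0,n}|_{\ker P_0}\|+\gamma n\big)
$$
is finite and nonnegative, and $u-u\circ\theta\le\log^+\|\mathcal A_0\|+\gamma$. By the ergodic theorem applied to $u-u\circ\theta$, the sequence $u(\theta^n\omega)/n$ converges almost surely. The limit is zero, because the sequence tends to zero in probability. The second bound follows.

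The first bound is proved in the same way, using $u=\sup_{n\ge0}(\log\|\mathcal A_{0,n}\|-\epsilon n/2)$.

## Appendix C. Weighted bounds on the linearization

For a weight $\varpi>0$ on $\mathbb Z^2_0$, let $\|v\|_\varpi=\sup_k\varpi(k)|\hat v(k)|$.

**Lemma C.1.** *Suppose that $\varpi(k)\le C_0\langle k-k'\rangle^m\varpi(k')$ for all $k,k'$, and that $w$ lies in a bounded subset of $C([0,1];\mathcal S)$. Then, for $0\le s<t\le1$,*
$$
\big\|(J_{s,t}-e^{\nu(t-s)\Delta})v\big\|_\varpi\le C(t-s)^{1/2}\|v\|_\varpi, \tag{C.1}
$$
$$
\|J_{s,t}v\|_{|k|^3\varpi}\le C(t-s)^{-3/2}\|v\|_\varpi. \tag{C.2}
$$
*The constant depends only on $\nu$, $C_0$, $m$ and the bounded set.*

*Proof.* We have $|c(l,k-l)|\le|l|\,|k-l|$, and $\hat w$ decays rapidly. Hence $\|L_wv\|_{|k|^{-1}\varpi}\le C\|v\|_\varpi$. The heat semigroup gains a factor $|k|^\sigma$ at the cost of $Ct^{-\sigma/2}$.

Duhamel's formula and the singular Gronwall lemma now show that $J_{s,t}$ is bounded for $\|\cdot\|_\varpi$, and give (C.1). The same formula gives
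$$
\|J_{s,t}v\|_{|k|^{1/2}\varpi}\le C(t-s)^{-1/4}\|v\|_\varpi .
$$
Applying this on six consecutive subintervals of equal length proves (C.2). ∎

## References

1. A. Avila, M. Viana. Extremal Lyapunov exponents: an invariance principle and applications. *Invent. Math.* 181 (2010).
2. Y. Bakhtin, J. C. Mattingly. Malliavin calculus for infinite-dimensional systems with additive noise. *J. Funct. Anal.* 249 (2007).
3. C. Bardos, L. Tartar. Sur l'unicité rétrograde des équations paraboliques et quelques questions voisines. *Arch. Rational Mech. Anal.* 50 (1973).
4. J. Bedrossian, S. Punshon-Smith. Chaos in stochastic 2d Galerkin–Navier–Stokes. *Comm. Math. Phys.* 405 (2024).
5. C. Bonatti, M. Viana. Lyapunov exponents with multiplicity 1 for deterministic products of matrices. *Ergodic Theory Dynam. Systems* 24 (2004).
6. I. Ya. Goldsheid, G. A. Margulis. Lyapunov indices of a product of random matrices. *Russian Math. Surveys* 44 (1989).
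7. Y. Guivarc'h, A. Raugi. Frontière de Furstenberg, propriétés de contraction et théorèmes de convergence. *Z. Wahrsch. Verw. Gebiete* 69 (1985).
8. M. Hairer, J. C. Mattingly. Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing. *Ann. of Math.* 164 (2006).
9. M. Hairer, J. C. Mattingly. Spectral gaps in Wasserstein distances and the 2D stochastic Navier–Stokes equations. *Ann. Probab.* 36 (2008).
10. M. Hairer, J. C. Mattingly. A theory of hypoellipticity and unique ergodicity for semilinear stochastic PDEs. *Electron. J. Probab.* 16 (2011).
11. M. Hairer, S. Punshon-Smith, T. Rosati, J. Yoo. Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier–Stokes equations. *Duke Math. J.* (preprint 2024).
12. M. Hairer, T. Rosati. Spectral gap for projective processes of linear SPDEs. *Comm. Amer. Math. Soc.* (2025).
13. S. Kuksin, V. Nersesyan, A. Shirikyan. Exponential mixing for a class of dissipative PDEs with bounded degenerate noise. *Geom. Funct. Anal.* 30 (2020).
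14. S. Kuksin, A. Shirikyan. *Mathematics of Two-Dimensional Turbulence.* Cambridge University Press, 2012.
15. F. Ledrappier. Positivity of the exponent for stationary sequences of matrices. In *Lyapunov Exponents*, Lecture Notes in Math. 1186, Springer, 1986.
16. Z. Lian, R. Liu, K. Lu. Unique ergodicity for the projective process of the 2D Navier–Stokes equation with nondegenerate noise. arXiv:2608.18075.
17. Z. Lian, K. Lu. Lyapunov exponents and invariant manifolds for random dynamical systems in a Banach space. *Mem. Amer. Math. Soc.* 206 (2010).
18. J. C. Mattingly, É. Pardoux. Malliavin calculus for the stochastic 2D Navier–Stokes equation. *Comm. Pure Appl. Math.* 59 (2006).
19. D. Ocone. Stochastic calculus of variations for stochastic partial differential equations. *J. Funct. Anal.* 79 (1988).
20. S. Punshon-Smith, T. Rosati. Unique ergodicity of projective cocycles over the 2D stochastic Navier–Stokes equations. arXiv:2609.01697.
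21. K. Rowan. Superexponential dissipation enhancement on $\mathbb T^d$. Preprint, 2025.
22. D. Ruelle. Characteristic exponents and invariant manifolds in Hilbert space. *Ann. of Math.* 115 (1982).
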